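\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Limit cycles and homogeneous nonlinearities]
{On the number of limit cycles of planar systems with homogeneous nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider planar vector fields which are the sum of a linear center and a homogeneous polynomial vector field of degree $n$. We prove that no polynomial in $n$ bounds their number of limit cycles: for every $q$ and every sufficiently large odd $n$, one of them has more than $n^q$ hyperbolic limit cycles surrounding the origin. We first convert the real roots of a sum of products of sparse polynomials into fixed points of a composition of translated powers. We then realize every such composition, in a degree linear in its length, as a limit of return maps. The conclusion follows from the recent disproof of the real $\tau$-conjecture. As an application, the cyclicity of the singular point of the Hamiltonian $(x^2+y^2)^{\nu+1}$ grows faster than every power of $\nu$.
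\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns Hilbert's 16th problem for the systems
\begin{equation}\label{hom}
\left\{
\begin{aligned}
\dot x&=-y+P_n(x,y),\\
\dot y&=x+Q_n(x,y),
\end{aligned}
\right.
\end{equation}
where $P_n,Q_n$ are real homogeneous polynomials of degree $n$. They are known as {\it systems with homogeneous nonlinearities}. Let $\mathcal H(n)$ be the supremum of the number of hyperbolic limit cycles of \eqref{hom} which surround the origin. The problem is to estimate $\mathcal H(n)$, and first of all to decide whether it grows polynomially.

The family \eqref{hom} has only $2n+2$ coefficients and is a classical test case. Bautin \cite{Bau} and Sibirskii \cite{Sib} found the cyclicity of the origin for $n=2$ and $n=3$. Cherkas \cite{Che} transformed \eqref{hom} into an Abel equation. This yields bounds independent of $n$ when certain trigonometric polynomials do not change sign, see Carbonell and Llibre \cite{CaL} and Coll, Gasull and Prohens \cite{CGP}. Much less is known without sign conditions. In particular, we know of no superlinear lower bound for $\mathcal H(n)$ in the literature.

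For the Hilbert number $H(n)$ of all vector fields of degree $n$, the existence of a polynomial bound is Smale's 13th problem \cite{Sma}. The finiteness of $H(n)$ has been announced in \cite{OAI}. Christopher and Lloyd \cite{ChL} obtained a lower bound of order $n^2\log n$. Recently Liu, Qin and Sun \cite{LQS} reached $n^{2.221}$, and Lundberg \cite{Lun} reached $n^4$, which is the best published order known to us. The vector fields in these papers are not of the form \eqref{hom}. We prove that
\begin{equation}\label{goal}
\lim_{n\to\infty,\ n\ \mathrm{odd}}\ \frac{\log\mathcal H(n)}{\log n}=+\infty .
\end{equation}
Thus a polynomial bound fails already for a linear center with a single homogeneous nonlinear term. We do not treat even $n$, and we give no explicit rate in \eqref{goal}.

The proof uses one recent result. We say that a polynomial is {\it of type} $(k,r,t)$ if it is nonzero and can be written as
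\begin{equation}\label{sps}
S(x)=\sum_{i=1}^k\prod_{j=1}^r f_{ij}(x),
\end{equation}
where each $f_{ij}\in\R[x]$ has at most $t$ monomials. Koiran's real $\tau$-conjecture \cite{Koi} predicted that such polynomials have few real roots. It is disproved in the preprint \cite[Theorem 1.1 and Section 5.1]{Tau}, through a counterexample for Newton polygons and an implication due to Hrube\v{s}.

\begin{theorem}[\cite{Tau}]\label{tau}
No polynomial in $krt$ bounds the number of distinct real roots of all polynomials of type $(k,r,t)$.
\end{theorem}

Our contribution is an explicit lower bound for $\mathcal H(n)$ in terms of any given polynomial \eqref{sps}. This bound does not depend on Theorem \ref{tau}, which enters only when we deduce growth rates such as \eqref{goal}.

The link between \eqref{sps} and \eqref{hom} is provided by compositions of maps $x\mapsto x^\alpha+c$. These describe the return maps of unfolded hyperbolic polycycles, see Mourtada \cite{Mou} and Panazzolo \cite{Pan}. The closest earlier work is \cite{LQS}, from which we take two ideas. One is to multiply the zeros of a first variation by conjugating power flows with members of the family. The other is to realize the resulting composition near a polycycle. In \cite{LQS} the multiplication uses one explicit function with $367$ zeros, and the polycycle belongs to a general polynomial vector field. Here we need arbitrary sums of products, and a polycycle compatible with the form \eqref{hom}.

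The plan is the following. In Section \ref{words} we construct short compositions with many fixed points, see Proposition \ref{many}. In Section \ref{host} we realize them by Li\'enard equations on the cylinder, see Proposition \ref{real}. The main result, Theorem \ref{main}, is stated and proved in Section \ref{count}. The last section applies the construction to the cyclicity of a homogeneous center.

\section{Compositions of translated powers}\label{words}

We work in the coordinate $u=\log x$, on the fixed interval $I=[-1,1]$. For $\alpha>0$ and $c\in\R$, the {\it letter}
$$
T_{\alpha,c}(u)=\frac1\alpha\log(e^{\alpha u}+c)
$$
is an increasing analytic diffeomorphism, defined where $e^{\alpha u}+c>0$. Its inverse is $T_{\alpha,-c}$. A {\it word} of length $L$ is a composition of $L$ letters, on its natural open domain. Its inverse is a word of the same length.We say that a function $F$ has $M$ {\it alternations} on an interval if that interval contains points $u_0<\dots<u_M$ with $F(u_{i-1})F(u_i)<0$ for $1\le i\le M$. This property is stable under small uniform perturbations.

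\subsection{First variations}

Consider families
$$
W_\varepsilon=T_{\alpha_L,c_L(\varepsilon)}\circ\dots\circ T_{\alpha_1,c_1(\varepsilon)},
$$
where the $c_i$ are affine functions of $\varepsilon$, and $W_0$ is defined and equal to the identity on $I$. Then $W_\varepsilon(u)$ is analytic in $(u,\varepsilon)$ near $I\times\{0\}$. Let $\V_L\subset C(I)$ be the set of the first variations $\partial_\varepsilon W_\varepsilon|_{\varepsilon=0}$ of all such families.

Rescaling $\varepsilon$, composing families, and using $T_{\alpha,\alpha\varepsilon}$, we obtain
\begin{equation}\label{Vrules}
\R\,\V_L\subset\V_L,\qquad \V_L+\V_{L'}\subset\V_{L+L'},\qquad e^{-\alpha u}\in\V_1\quad(\alpha>0).
\end{equation}
In particular $\V_L\subset \V_{L+1}$. A positive factor does not affect alternations, so we also introduce
$$
\W_L=\Big\{F\in C(I):\ \lim_{K\to+\infty}\operatorname{dist}\big(F,\,e^{Ku}\V_L\big)=0\Big\},
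$$
where the distance is that of the uniform norm. The set $\W_L$ is closed. From \eqref{Vrules} and the definition,
\begin{equation}\label{Wrules}
\begin{gathered}
\R\,\W_L\subset\W_L,\qquad \W_L+\W_{L'}\subset\W_{L+L'},\\
1\in\W_1,\qquad e^{\beta u}\W_L=\W_L\quad(\beta\in\R).
\end{gathered}
\end{equation}

\begin{lemma}\label{exp}
If $V\in\V_L$, then $e^V\in\W_{2L+1}$.
\end{lemma}

\begin{proof}
Let $W_\varepsilon$ have first variation $V$. For large $K$ the word $G_K=W_{-1/K}$ is defined on $I$, and
$$
G_K(u)=u-K^{-1}V(u)+O(K^{-2})\quad\text{in } C^1(I).
$$
For fixed $K$, the family $G_K^{-1}\circ T_{K,K\varepsilon}\circ G_K$ has length $2L+1$ and is the identity on $I$ at $\varepsilon=0$. Its first variation is $V_K=e^{-KG_K}/G_K'$. Hence $e^{Ku}V_K=e^{V}+O(K^{-1})$.
\end{proof}

\subsection{Products}

We now pass from exponentials to products, at polynomial cost. Newton's identities and interpolation are standard tools for this purpose in algebraic complexity, cf.\ \cite{SW}. Quasi-homogeneity allows us to keep track of the factors $e^{Ku}$.

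\begin{lemma}\label{coef}
Let $F_i\in\W_{L_i}$ for $1\le i\le m$, put $L=\sum L_i$, and let $d_1,\dots,d_m,r$ be positive integers. Let $E(F_1,\dots,F_m)$ be the coefficient of $s^r$ in $\exp(\sum_i s^{d_i}F_i)$. Then
$$
E(F_1,\dots,F_m)\in\W_{(r+1)(2L+1)}.
$$
\end{lemma}

\begin{proof}
First take $V_i\in\V_{L_i}$. By \eqref{Vrules} and Lemma \ref{exp}, the function $A(s)=\exp(\sum s^{d_i}V_i)$ belongs to $\W_{2L+1}$ for every real $s$. Uniformly on $I$,
$$
E(V_1,\dots,V_m)=\lim_{h\to0}\frac1{r!\,h^r}\sum_{j=0}^r(-1)^{r-j}\binom rj A(jh).
$$
Therefore $E(V_1,\dots,V_m)\in\W_{(r+1)(2L+1)}$.

Now choose $V_{i,K}\in\V_{L_i}$ such that $e^{d_iKu}V_{i,K}\to F_i$ as $K\to+\infty$. The polynomial $E$ is quasi-homogeneous of degree $r$ for the weights $d_i$, so
$$
E(e^{d_1Ku}V_{1,K},\dots,e^{d_mKu}V_{m,K})=e^{rKu}E(V_{1,K},\dots,V_{m,K}).
$$
The right side lies in the closed set $\W_{(r+1)(2L+1)}$ by \eqref{Wrules}. The left side tends to $E(F_1,\dots,F_m)$.
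\end{proof}

\begin{corollary}\label{prod}
If $F_1,\dots,F_r\in\W_L$, then $F_1\cdots F_r\in\W_{26r^4L}$.
\end{corollary}

\begin{proof}
Let $1\le d\le r$. Since $F_j^d/d!$ is the coefficient of $s^d$ in $e^{sF_j}$, Lemma \ref{coef} gives $F_j^d\in\W_{6rL}$. Thus $p_d=\sum_jF_j^d\in\W_{6r^2L}$. Moreover
$$
\prod_{j=1}^r(1+sF_j)=\exp\Big(\sum_{d=1}^r\frac{(-1)^{d-1}}{d}\,s^dp_d\Big)+O(s^{r+1}).
$$
Compare the coefficients of $s^r$ and apply Lemma \ref{coef} again. The resulting length is $(r+1)(12r^3L+1)\le26r^4L$.
\end{proof}

\subsection{Words with many fixed points}

\begin{proposition}\label{many}
Let $S$ be of type $(k,r,t)$, with $N\ge1$ distinct positive roots, and put $C=79kr^4t$. For every integer $j\ge0$ there is a word $W$ of length $2C^j$, defined on $I$, such that $W(u)-u$ has $N^j$ alternations on $I$.
\end{proposition}

\begin{proof}
Suppose that $S$ changes sign at $N_0$ of these roots, has a local minimum at $N_+$ of them, and has a local maximum at the other $N_-$. For small $\eta>0$, the functions $S-\eta$ and $S+\eta$ have respectively $N_0+2N_+$ and $N_0+2N_-$ alternations on $(0,\infty)$. One of these numbers is at least $N$. So for some real $\eta$ the function
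$$
\Psi(z)=S(e^z)+\eta
$$
has $N$ alternations, at points $z_0<\dots<z_N$.

We claim that if $V\in\V_L$ has $M$ alternations, then some element of $\V_{CL}$ has $MN$ alternations. Let $V$ alternate at $u_0<\dots<u_M$. Choose $\Lambda>0$ such that
$$
\Lambda\min_i|V(u_i)|>\max_l|z_l|.
$$
On each interval $(u_{i-1},u_i)$ the function $\Lambda V$ takes the values $z_0,\dots,z_N$, in this order or in the opposite order. Hence $\Psi(\Lambda V)$ has $MN$ alternations on $I$.

By Lemma \ref{exp}, $e^{a\Lambda V}\in\W_{3L}$ for every real $a$. Each factor $f$ in \eqref{sps} therefore satisfies $f(e^{\Lambda V})\in\W_{3tL}$. Corollary \ref{prod} and \eqref{Wrules} give
$$
\Psi(\Lambda V)\in\W_{78kr^4tL+1}\subset\W_{CL}.
$$
Approximating $\Psi(\Lambda V)$ by $e^{Ku}\widetilde V$ with $\widetilde V\in\V_{CL}$ proves the claim.

The function $e^{-u}-e^{-2u}\in\V_2$ has one alternation on $I$. By induction, some $V\in\V_{2C^j}$ has $N^j$ alternations. If $W_\varepsilon$ is the corresponding family, then $(W_\varepsilon(u)-u)/\varepsilon\to V(u)$ uniformly. We take $W=W_\varepsilon$ with $\varepsilon>0$ small.
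\end{proof}

\section{Realization by Li\'enard equations on the cylinder}\label{host}

In this section we consider the scalar equation
\begin{equation}\label{lien}
\frac{dv}{d\theta}=-\varphi(\theta)-\frac{\chi(\theta)}{v},\qquad v>0,
\end{equation}
where $\varphi,\chi$ are real trigonometric polynomials. Its {\it displacement} at $\theta_*$ is $v(\theta_*+2\pi)-v(\theta_*)$, regarded as a function of $v(\theta_*)$.

\begin{proposition}\label{real}
Let $W$ be a word of length $\ell$, defined on $I$, such that $W(u)-u$ has $M$ alternations on $I$. Then there are $\theta_*\in\R$, a compact interval $J\subset(0,\infty)$, and an equation \eqref{lien} with
$$
\deg\varphi,\ \deg\chi\le12\ell+6,\qquad \int_0^{2\pi}\varphi\,d\theta=0,
$$
whose displacement at $\theta_*$ is defined on $J$ and has $M$ alternations there.
\end{proposition}

The proof occupies the rest of the section. Write $W=T_{\alpha_\ell,c_\ell}\circ\dots\circ T_{\alpha_1,c_1}$ and put $m=2\ell+1$. For $1\le j\le \ell$ set
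$$
(r_{2j-1},a_{2j-1})=(\alpha_j,c_j),\qquad (r_{2j},a_{2j})=(1/\alpha_j,0).
$$
Complete these data by
$$
r_m=r_{2m}=1,\qquad r_{2m-i}=1/r_i\quad(1\le i<m),\qquad a_i=0\quad(m\le i\le 2m).
$$
Both $r_1\cdots r_{m-1}$ and $r_m\cdots r_{2m}$ equal $1$. Consequently the composition of the maps
\begin{equation}\label{maps}
X\mapsto X^{r_i}+a_i,\qquad i=1,\dots,2m,
\end{equation}
applied in this order, is $X\mapsto e^{W(\log X)}$. For $X\in e^I$ all the intermediate values are positive. Indices are understood modulo $2m$, unless stated otherwise.

\subsection{A reversible polycycle with prescribed ratios}

Put $\theta_i=i\pi/m$ and $p_i=(-1)^i(r_i-1)/(r_i+1)$. Then $|p_i|<1$ and $p_{-i}=-p_i$. The normalized Fej\'er kernel
$$
\kappa(\theta)=\Big(\frac{\sin m\theta}{2m\sin(\theta/2)}\Big)^2
$$
is an even nonnegative trigonometric polynomial of degree $2m-1$. It equals $1$ at $\theta_0$ and vanishes at the other nodes. The sum $\sum_{i=1}^{2m}\kappa(\theta-\theta_i)$ has period $\pi/m$ and degree less than $2m$, so it is identically $1$. It follows that
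$$
p(\theta)=\sum_{i=1}^{2m}p_i\,\kappa(\theta-\theta_i)
$$
is odd, with $p(\theta_i)=p_i$ and $|p|<1$ everywhere. Let
$$
\sigma=\sin m\theta,\qquad \varphi=2\sigma'p+\sigma p',\qquad \psi=\sigma\sigma'(p^2-1).
$$
Both $\varphi$ and $\psi$ are odd and have degree at most $6m=12\ell+6$. In particular $\varphi$ has mean zero. This is a periodic version of the Li\'enard equations with hyperelliptic invariant curves, cf.\ \.Zo\l\k{a}dek \cite{Zol}.

On the cylinder $(\R/2\pi\mathbb Z)\times\R$ consider
\begin{equation}\label{cyl}
X_c:\qquad \dot\theta=v,\qquad \dot v=-\varphi(\theta)v-\psi(\theta)+c(\theta).
\end{equation}
The parameter $c$ ranges over the space $\mathcal T$ of trigonometric polynomials of degree at most $m$.

\begin{lemma}\label{poly}
The curve $\Gamma=\{v=|\sigma|-\sigma p\}$ is a polycycle of $X_0$. Its vertices are the hyperbolic saddles $(\theta_i,0)$, with hyperbolicity ratios $r_i$. The orbits close to $\Gamma$ and above it are closed.
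\end{lemma}

\begin{proof}
For $v=\sigma(\pm1-p)$ we have $v'+\varphi=\sigma'(\pm1+p)$. Hence
$$
v(v'+\varphi)+\psi=\sigma\sigma'(1-p^2)+\psi=0,
$$
and both curves are invariant. On $(\theta_i,\theta_{i+1})$ one of them is positive and the other is negative, because $|p|<1$. The positive one is an arc of $\Gamma$ running from $(\theta_i,0)$ to $(\theta_{i+1},0)$.

The eigenvalues at $(\theta_i,0)$ are $\sigma'(\theta_i)(\pm1-p_i)$, that is,
$$
m\big(1-(-1)^ip_i\big)>0,\qquad -m\big(1+(-1)^ip_i\big)<0.
$$
The modulus of the second divided by the first is $r_i$. The two separatrices not contained in $\Gamma$ lie in $v<0$, so there is a single hyperbolic sector above $\Gamma$ at each vertex.

The nearby orbits above $\Gamma$ are thus graphs of solutions of \eqref{lien} with $\chi=\psi$. Since $\varphi$ and $\psi$ are odd, these solutions are even. They satisfy $v(-\pi)=v(\pi)$ and are therefore periodic.
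\end{proof}

\subsection{Breaking the connections}

Let $\Sigma_i$ be the line $\theta=\theta_i-\pi/(2m)$. For small $c$ the saddles persist and remain on $v=0$. Their hyperbolicity ratios $r_i(c)$ are smooth in $c$. Consider the upper separatrices of the $i$th saddle. The stable one meets $\Sigma_i$ at a height $v_i^s(c)$, and the unstable one meets $\Sigma_{i+1}$ at a height $v_i^u(c)$. Put
$$
b_i(c)=v_i^u(c)-v_{i+1}^s(c).
$$
The map $b=(b_1,\dots,b_{2m})$ is smooth and $b(0)=0$.

\begin{lemma}\label{onto}
The differential $db(0):\mathcal T\to\R^{2m}$ is surjective.
\end{lemma}

\begin{proof}
Let $(\theta(t),v(t))$ be the connection from $(\theta_i,0)$ to $(\theta_{i+1},0)$, with $t=0$ on $\Sigma_{i+1}$. Since $\operatorname{div}X_0=-\varphi$, Melnikov's formula (see \cite[Chapter 6]{Chi}) reads
$$
db_i(0)\,c=\frac1{v(0)}\int_{-\infty}^{\infty}\exp\Big(\int_0^t\varphi(\theta(s))\,ds\Big)\,v(t)\,c(\theta(t))\,dt.
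$$
The integral converges absolutely, and the weight multiplying $c$ is positive.

Suppose that $\sum\beta_i\,db_i(0)=0$ with $\beta\ne0$. Choose $e_i\in\{1,-1\}$ such that $e_i\beta_i=|\beta_i|$. The set $Z$ of the indices with $e_{i-1}\ne e_i$ has even cardinality, at most $2m$. Hence
$$
c(\theta)=\pm\prod_{i\in Z}\sin\frac{\theta-\theta_i}{2}
$$
belongs to $\mathcal T$. For a suitable choice of $\pm$, it has the sign $e_i$ on $(\theta_i,\theta_{i+1})$ for every $i$. Then $\sum\beta_i\,db_i(0)\,c>0$, a contradiction.
\end{proof}

\subsection{The rescaled return map}

On $\Sigma_i$ we use the coordinate $\xi=v-v_i^s(c)$. The asymptotic formula for the Dulac map of a smooth family of hyperbolic saddles \cite{Mou,MV} gives the transition from $\Sigma_i$ to $\Sigma_{i+1}$, for small $\xi>0$, in the form
\begin{equation}\label{dulac}
\Pi_i(\xi,c)=b_i(c)+\xi^{r_i(c)}\big(A_i(c)+R_i(\xi,c)\big).
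\end{equation}
Here $A_i$ is continuous and positive, and $R_i(\xi,c)\to0$ as $\xi\to0^+$, uniformly for $c$ near $0$.

The corresponding arcs of orbits lie in $v>0$. Indeed, near the saddle they lie above the two upper separatrices, and elsewhere they are close to $\Gamma$. They are therefore solutions of \eqref{lien} with $\chi=\psi-c$.

\begin{proof}[Proof of Proposition \ref{real}]
For small $\delta>0$ define $\delta_1,\dots,\delta_{2m+1}$ by
$$
\delta_1=\delta,\qquad \delta_{i+1}=A_i(0)\,\delta_i^{r_i}.
$$
Each $\delta_i$ is a positive constant times a positive power of $\delta$. Since $\prod r_i=1$, we have $\delta_{2m+1}=B\delta$ for a constant $B$. By \eqref{dulac}, the return map of $X_0$ sends $\delta$ to $B\delta(1+o(1))$. This map is the identity by Lemma \ref{poly}, so $B=1$.

By Lemma \ref{onto}, $b$ has a smooth local right inverse vanishing at $0$. We can thus choose $c=c_\delta$ such that
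$$
b_i(c_\delta)=a_i\delta_{i+1}\quad(1\le i\le 2m),\qquad c_\delta=O(\delta^{\gamma})
$$
for some $\gamma>0$. Then $(r_i(c_\delta)-r_i)\log\delta_i\to0$, and \eqref{dulac} implies
$$
\lim_{\delta\to0}\frac{\Pi_i(\delta_iX,c_\delta)}{\delta_{i+1}}=X^{r_i}+a_i,
$$
uniformly on compact subsets of $X>0$.

These limits are the maps \eqref{maps}. Consequently, for small $\delta$, the return map $\Pi$ of $X_{c_\delta}$ on $\Sigma_1$ is defined on $\delta e^I$, and
$$
\frac{\Pi(\delta e^u)-\delta e^u}{\delta}\longrightarrow e^{W(u)}-e^u
$$
uniformly on $I$. The limit has $M$ alternations. It remains to fix a small $\delta$ and to take
$$
\chi=\psi-c_\delta,\qquad \theta_*=\frac{\pi}{2m},\qquad J=v_1^s(c_\delta)+\delta e^I. \qedhere
$$
\end{proof}

\section{Limit cycles of systems with homogeneous nonlinearities}\label{count}

We can now state the main result.

\begin{theorem}\label{main}
Let $S$ be a polynomial of type $(k,r,t)$ with $N\ge1$ distinct positive roots, and put $C=79kr^4t$. For every integer $j\ge0$ and every odd $n\ge48C^j+13$, there is a system \eqref{hom} of degree $n$ with at least $N^j$ hyperbolic limit cycles surrounding the origin.
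\end{theorem}

Let $\varphi,\chi$ be given by Propositions \ref{many} and \ref{real}, with $\ell=2C^j$ and $M=N^j$. Since $\varphi$ has mean zero, it has a primitive $\Phi$ which is a trigonometric polynomial of the same degree. We need a slightly perturbed form of \eqref{lien}.

\begin{lemma}\label{pert}
There are $R>0$ and $\eta\in\R$ such that the equation
\begin{equation}\label{pertlien}
\frac{dv}{d\theta}=-\varphi-\frac{(\chi+\eta)(v+R+\Phi)}{Rv}
\end{equation}
has at least $M$ solutions of period $2\pi$ which satisfy $v>0$ and $v+R+\Phi>0$ and have multiplier different from $1$.
\end{lemma}

\begin{proof}
The solutions of \eqref{lien} starting in $J$ fill a compact subset of $v>0$ over $[\theta_*,\theta_*+2\pi]$. Near this set, \eqref{pertlien} converges to \eqref{lien} as $R\to\infty$ and $\eta\to0$. Fix a large $R$. For all small $\eta$, the displacement $D(\cdot,\eta)$ of \eqref{pertlien} is defined on $J$ and has $M$ alternations. Moreover, both inequalities hold along the corresponding solutions.

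The derivative of the right side of \eqref{pertlien} with respect to $\eta$ is negative. The variational equation then gives $\partial_\eta D<0$, so $\{D=0\}$ is a smooth curve. By Sard's theorem, we may take $\eta$ to be a regular value of the projection of this curve to the $\eta$-axis. The zeros of $D(\cdot,\eta)$ in the interior of $J$ are then simple, and there are at least $M$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $d=n-1$. This number is even, and $d/2\ge12\ell+6$. Let $(\rho,\omega)$ be polar coordinates and let $\theta=2\omega$. Define
$$
f=\frac{2(\chi+\eta)}{dR},\qquad g=-R-\Phi .
$$
These are trigonometric polynomials in $\theta$ of degree at most $d/2$. Therefore $F=\rho^df(2\omega)$ and $G=\rho^dg(2\omega)$ are homogeneous polynomials of degree $d$ in $(x,y)$. Take
$$
P_n=xF-yG,\qquad Q_n=yF+xG.
$$
System \eqref{hom} becomes $\dot\rho=\rho F$, $\dot\omega=1+G$. For $Y=\rho^{-d}$ we find
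$$
\dot Y=-d\,f(\theta),\qquad \dot\theta=\frac{2(Y+g(\theta))}{Y}.
$$
Set $v=Y+g$, so that $Y=v+R+\Phi$. In the region $v>0$, $Y>0$ we have $\dot\theta>0$ and
$$
\frac{dv}{d\theta}=g'-\frac{d\,fY}{2v}=-\varphi-\frac{(\chi+\eta)(v+R+\Phi)}{Rv}.
$$
This is \eqref{pertlien}. Each solution $v$ given by Lemma \ref{pert} thus defines a closed orbit
$$
\rho=\big(v(2\omega)+R+\Phi(2\omega)\big)^{-1/d}
$$
surrounding the origin, and distinct solutions define distinct orbits. The multiplier of the orbit is the square of the positive multiplier of $v$. It differs from $1$, so the orbit is a hyperbolic limit cycle.
\end{proof}

\begin{corollary}\label{super}
For every $q>0$ we have $\mathcal H(n)>n^q$ for all sufficiently large odd $n$.
\end{corollary}

\begin{proof}
The polynomials $S(x)$ and $S(-x)$ have the same type. If $N\le C^{q+1}$ held for every $S$, then a polynomial of type $(k,r,t)$ would have at most $2C^{q+1}+1$ distinct real roots. This contradicts Theorem \ref{tau}. Fix therefore an $S$ with $N>C^{q+1}$.

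For a large odd $n$, choose $j$ with $48C^j\le n-13<48C^{j+1}$. Theorem \ref{main} gives
$$
\mathcal H(n)\ge N^j\ge\Big(\frac{n-13}{48C}\Big)^{q+1},
$$
which exceeds $n^q$ when $n$ is large.
\end{proof}

Corollary \ref{super} is the statement \eqref{goal}.

\section{Application}

We end with a local consequence. The homogeneous Hamiltonian system
\begin{equation}\label{center}
\dot x=-y(x^2+y^2)^\nu,\qquad \dot y=x(x^2+y^2)^\nu
\end{equation}
has a global center. The limit cycles which bifurcate from its open period annulus were studied by Buic\u{a}, Gin\'e and Llibre \cite{BGL}. We consider instead the singular point itself. Its {\it cyclicity} is the supremum of the number of limit cycles which tend to the origin along a family of polynomial systems of degree at most $2\nu+1$ converging to \eqref{center}.

\begin{theorem}
For every $q>0$ and all sufficiently large $\nu$, the cyclicity of the origin of \eqref{center} exceeds $\nu^q$. More precisely, there is a homogeneous vector field $Z$ of degree $2\nu-1$ such that, for every $\varepsilon>0$, the sum of \eqref{center} and $\varepsilon Z$ has more than $\nu^q$ hyperbolic limit cycles within distance $O(\sqrt\varepsilon)$ of the origin.
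\end{theorem}

\begin{proof}
Fix $S$ with $N>C^{q+1}$, as in the proof of Corollary \ref{super}. Let $j$ be the largest integer with $24C^j+7\le\nu$. Then $N^j>\nu^q$ when $\nu$ is large.

Take $\varphi,\chi,\Phi,R,\eta$ as in Section \ref{count}, with $\ell=2C^j$ and $M=N^j$, and put
$$
f=-\frac{\chi+\eta}{R},\qquad g=-R-\Phi .
$$
Their degrees are at most $12\ell+6\le\nu-1$. Hence $F=\rho^{2\nu-2}f(2\omega)$ and $G=\rho^{2\nu-2}g(2\omega)$ are homogeneous polynomials. Let $Z=(xF-yG,\ yF+xG)$.

In the variables $\theta=2\omega$ and $Y=\rho^2/\varepsilon$, the perturbed system reads
$$
\dot Y=2\rho^{2\nu}f,\qquad \dot\theta=2\rho^{2\nu}\,\frac{Y+g}{Y}.
$$
Thus $v=Y+g$ satisfies \eqref{pertlien} again, and this equation does not involve $\varepsilon$. The solutions of Lemma \ref{pert} give at least $N^j$ hyperbolic limit cycles
$$
\rho^2=\varepsilon\big(v(2\omega)+R+\Phi(2\omega)\big),
$$
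all of which shrink to the origin as $\varepsilon\to0$.
\end{proof}

\end{document}
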